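# The sketching complexity of Schatten norms, up to constant factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, how many linear measurements are needed to estimate the Schatten-$p$ norm of an $n\times n$ matrix within a factor $1\pm\varepsilon$, for every finite $p>0$ that is not an even integer. For the nuclear norm the answer is $\Theta(n^2/\max\{1,\varepsilon\log n\}^2)$. This improves both the upper and the lower bound of Yang (2026) and settles the joint dependence on $n$ and $\varepsilon$. We also show that a factor-$D$ approximation of the nuclear norm needs $\widetilde\Omega(n^2/D^4)$ measurements.

## 1. Introduction

For $A\in\mathbb R^{n\times n}$ let $\|A\|_p=(\sum_i\sigma_i(A)^p)^{1/p}$. A *linear sketch* of dimension $k$ is a random linear map $\mathbb R^{n\times n}\to\mathbb R^k$, drawn independently of the input, together with a measurable decoder that knows the map. Let $k_{p,\varepsilon}(n)$ be the least $k$ for which some sketch outputs a value in $(1\pm\varepsilon)\|A\|_p$ with probability at least $2/3$ for every fixed $A$.

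### Previous results

Li, Nguyễn and Woodruff [1] proved $k_{1,\varepsilon}(n)=\Omega(n)$. For even $p$ and fixed accuracy the answer is $\Theta(n^{2-4/p})$ [1, 2]. For all other finite $p$, the best bounds known to us are due to Yang [3]. The table compares them with ours for fixed $\varepsilon$. The exponent $A_{p,\varepsilon}$ is a large unspecified constant.

| Range | Lower bound [3] | Upper bound [3] | This paper |
|---|---|---|---|
| $p=1$ | $n^2/(\log n)^{A_{1,\varepsilon}}$ | $n^2(\log\log n)^2/\log n$ | $\Theta(n^2/\log^2 n)$ |
| $0<p<2$ | $n^2/(\log n)^{A_{p,\varepsilon}}$ | $n^2/(\log n)^{p/8}$ | $\Theta(n^2/\log^{2p} n)$ |
| $p>2$, not even | $n^2/(\log n)^{A_{p,\varepsilon}}$ | $n^2/(\log n)^{1/p^2}$ | $\Theta(n^2/\log^4 n)$ |

Yang leaves open both the optimal logarithmic factor and the joint dependence on $n$ and $\varepsilon$. We answer both questions.

### New results

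**Theorem 1.** Fix $p\in(0,\infty)\setminus\{2,4,6,\dots\}$ and $\varepsilon_0\in(0,1)$. For all $n\ge2$ and $0<\varepsilon\le\varepsilon_0$,
$$
k_{p,\varepsilon}(n)=\Theta\!\left(\frac{n^2}{\max\{1,\ \varepsilon^{1/p}\log n\}^{\,2\min(p,2)}}\right),
$$
with constants depending only on $p$ and $\varepsilon_0$. In particular,
$$
k_{1,\varepsilon}(n)=\Theta\!\left(\min\Big\{n^2,\ \frac{n^2}{\varepsilon^2\log^2 n}\Big\}\right).
$$

The upper bound is attained by a single two-sided Gaussian sketch $GAH^T$. The lower bound holds for all linear sketches.

Li and Woodruff [4] gave a factor-$D$ approximation of the nuclear norm from a sketch of size $\widetilde O(n^2/D^4)$. Our method shows that this is optimal up to logarithms.

**Theorem 2.** There is an absolute constant $c>0$ such that, for $2\le D\le\sqrt n$, every linear sketch whose output lies in $[\|A\|_1,D\|A\|_1]$ with probability at least $2/3$ for every $A$ has dimension at least $cn^2/(D^4\log^5n)$.

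### Ideas and credit

For the upper bound, we show that $GAH^T$ determines $\log\det(I+wA^TA)$ within additive error $O(1)$ over a range of $w$. We then approximate $\lambda^{p/2}$ by combinations of the functions $\log(1+w\lambda)$. Unlike in [3], no singular vectors are recovered.

For the lower bound, we use sums of independent rank-one matrices with moment-matched amplitudes, and change one amplitude at a time. These matrices are hidden under *low-rank* noise. The key fact, Proposition 10, says that noise of rank $O(\sqrt k)$ masks a $k$-dimensional observation as well as full Gaussian noise with the same entrywise variance.

Polynomial approximation and moment matching are classical tools for nonsmooth functionals [5]. Our scalar priors adapt the divided-difference construction of [3], with different nodes. Our treatment of the largest singular values also follows [3]. Lemma 8 refines the truncated second-moment calculation of [2]. The potential argument in Lemma 9 is in the spirit of [6]. Similar logarithmic rates were recently obtained for quantum spectrum estimation [7, 8], which is a different model; we do not use those results.

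### Notation and standard tools

Logarithms are natural, and $\|\cdot\|$ is the Euclidean or operator norm. Gaussian vectors and matrices have independent $N(0,1)$ entries unless stated otherwise. Constants $c,C>0$, and implied constants, may depend on $p$ and $\varepsilon_0$. Put
$$\alpha=p/2,\qquad \beta=\min(\alpha,1),\qquad m=\lfloor\alpha\rfloor+1 .$$

We use the following facts. See [9] for (T1)–(T3), [10] for (T4), and [11] for (T5).

- **(T1)** An $L$-Lipschitz function of a Gaussian vector exceeds its mean by $t$ with probability at most $e^{-t^2/2L^2}$. For $l\le n$, all singular values of an $n\times l$ Gaussian matrix lie within $\sqrt l+t$ of $\sqrt n$ with probability at least $1-2e^{-t^2/2}$.
- **(T2)** For Gaussian $z$, $\operatorname{Var}(z^TXz)\le2\|X\|_F^2$. A polynomial of degree two in $z$ has $L^4$ norm at most three times its $L^2$ norm.
- **(T3)** (Efron–Stein.) If a function of $l$ independent variables changes by at most $\Delta$ when one variable is changed, its variance is at most $l\Delta^2$.
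- **(T4)** (Koltchinskii–Lounici.) Let $G$ be an $s\times n$ Gaussian matrix, $\|X\|\le1$, $u\ge1$, and $v=(\|X\|_F^2+u)/s\le1$. Then $\|X^T(G^TG/s-I)X\|\le C\sqrt v$ with probability at least $1-e^{-u}$.
- **(T5)** (Jackson.) If $f\in C^q[-L,L]$ and $l\ge q$, some polynomial of degree at most $l$ approximates $f$ uniformly within $C_q(L/l)^q\|f^{(q)}\|_\infty$.

## 2. The upper bound

The sketch is $Y=GAH^T$, where $G,H$ are independent $s\times n$ Gaussian matrices and $4\le s\le n$. It has dimension $s^2$. Write $\lambda_i=\sigma_i(A)^2$ and
$$d_A(t)=\sum_i\frac{\lambda_i}{\lambda_i+t}.$$

### 2.1 Estimating log-determinants

Let $e_j(X)$ be the $j$th elementary symmetric polynomial in the squared singular values of $X$, and let $(s)_j=s(s-1)\cdots(s-j+1)$. For $w>0$ put
$$
F(w)=\prod_i(1+w\lambda_i)=\sum_j w^je_j(A),\qquad
\widehat F(w)=\sum_{0\le j\le s/2}w^j\,\frac{e_j(Y)}{(s)_j^2}.
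$$

**Lemma 3.** If $j\le s/2$ and $e_j(A)>0$, then $Z_j=e_j(Y)/\big((s)_j^2e_j(A)\big)$ satisfies $\mathbb EZ_j=1$ and $\mathbb EZ_j^{-1}\le36$. If $d_A(1/w)\le s/4$, then
$$\mathbb E\,|\log\widehat F(w)-\log F(w)|\le5 .$$

*Proof.* By rotation invariance and expansion in principal minors, $e_j(GA)$ has the law of
$$\sum_{|I|=j}\Big(\prod_{i\in I}\lambda_i\Big)\det(G_I^TG_I),$$
where $G_I$ consists of the columns indexed by $I$. Each determinant is distributed as a product of independent variables $\chi^2_s,\dots,\chi^2_{s-j+1}$. Its mean is $(s)_j$, and its reciprocal has mean $1/(s-2)_j$.

Thus $e_j(GA)/((s)_je_j(A))$ has mean one. By convexity of $1/x$, its reciprocal has mean at most
$$\frac{(s)_j}{(s-2)_j}=\frac{s(s-1)}{(s-j)(s-j-1)}\le6 .$$
Conditioning on $G$ and repeating the argument for $H$ proves the first claim.

The numbers $\pi_j=w^je_j(A)/F(w)$ form a probability distribution with mean $d_A(1/w)\le s/4$. By Markov's inequality, $\sum_{j\le s/2}\pi_j\ge1/2$. Now $\widehat F/F=\sum_{j\le s/2}\pi_jZ_j$, where terms with $e_j(A)=0$ are absent. Hence $\mathbb E[\widehat F/F]\le1$, and convexity gives $\mathbb E[F/\widehat F]\le72$. Since $|\log x|\le\log(x+1/x)$, Jensen's inequality gives the bound $\log73<5$. ∎

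### 2.2 Approximation by logarithms

**Lemma 4.** Let $P$ be a polynomial of degree at most $L$, where $L\ge1$, with $P(0)=0$ and $|P|\le1$ on $[0,1]$. Put $h_l=10^{-4}l/(2L)$ for $0\le l\le2L$. There are numbers $c_l$, linear in $P$, such that
$$
\sum_l|c_l|\le10^{8L},\qquad \sup_{0\le x\le1}\Big|P(x)-\sum_lc_l\log(1-h_lx)\Big|\le2^{-L}.
$$

*Proof.* Consider the Lagrange basis for the nodes $0,1/M,\dots,1$. The absolute values of all coefficients of all its members sum to at most
$$\sum_{l=0}^M\frac{(2M)^M}{l!\,(M-l)!}\le(4e)^M\le11^M .$$
Taking $M=L$ shows that $P=\sum_{j=1}^La_jx^j$ has $|a_j|\le11^L$.

Now take $M=2L$, write the basis as $\sum_j\ell_{lj}u^j$, and put $\rho=10^{-4}$. Then $\sum_l\ell_{lj}(l/M)^i=\mathbf 1_{i=j}$ for $0\le i,j\le M$. Define
$$c_l=-\sum_{j=1}^Lja_j\rho^{-j}\ell_{lj}.$$
We have $\sum_l|c_l|\le L\,11^{3L}\rho^{-L}\le10^{8L}$. The Taylor polynomial of degree $2L$ of $\sum_lc_l\log(1-h_lx)$ is exactly $P$. Each logarithm has remainder at most $\rho^{2L}$, so the error is at most $L(11^3\rho)^L\le2^{-L}$. ∎

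**Lemma 5.** Let $b>0$ and let $K\ge1$ be an integer. There are finitely supported signed measures $\mu_t$ on $(0,1/b]$, measurable in $t>0$ and of total variation at most $C_1^K$, such that for all $\lambda\ge0$,
$$
\left|\Big(\frac{\lambda}{\lambda+t}\Big)^m-\int\log(1+w\lambda)\,d\mu_t(w)\right|\le C\big(2^{-K}+e^{-2K\sqrt{t/b}}\big).
$$
Here $C_1$ and $C$ depend only on $m$.

*Proof.* Put $t'=\max(t,b)$ and $x=\lambda/(\lambda+t')$. Then
$$\log(1-hx)=\log\big(1+(1-h)\lambda/t'\big)-\log(1+\lambda/t').$$
By Lemma 4, it suffices to approximate $(\lambda/(\lambda+t))^m$ by a polynomial in $x$ of degree at most $mK$ that vanishes at $0$ and is bounded by $2^m$ on $[0,1]$.

For $t\ge b$, take $x^m$. For $t<b$, put $u=t/b$, so that $\lambda/(\lambda+t)=x/(u+(1-u)x)$. With $T_K$ the Chebyshev polynomial, define
$$
P_u(x)=\frac{x}{u+(1-u)x}\left(1-\frac{T_K(1-2x)}{T_K\big(\frac{1+u}{1-u}\big)}\right).
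$$
The bracket vanishes at the pole, so $P_u$ is a polynomial of degree at most $K$. Also
$$T_K\Big(\frac{1+u}{1-u}\Big)\ge\max\Big\{1,\ \frac12\Big(\frac{1+\sqrt u}{1-\sqrt u}\Big)^K\Big\}\ge\max\Big\{1,\ \frac12e^{2K\sqrt u}\Big\}.$$
Hence $|P_u|\le2$ on $[0,1]$, and $P_u(x)$ is within $2e^{-2K\sqrt u}$ of $\lambda/(\lambda+t)$. Take $P_u^m$. ∎

### 2.3 The decoder

Write $S=\|A\|_p^p=\sum_i\lambda_i^\alpha$.

**Proposition 6.** Let $0<\delta\le1/8$, and suppose $\delta^{1/p}\log n$ exceeds a sufficiently large constant. There are $s\le Cn/(\delta^{1/p}\log n)^{2\beta}$ and an estimator $\widehat S(Y)$ such that, whenever $S\le n$,
$$\mathbb P\big(|\widehat S-S|>\delta n\big)\le n^{-c}.$$

*Proof.* The hypothesis forces $n$ to be large and $\delta\ge(\log n)^{-p}$. Set
$$
K=\lfloor c_1\log n\rfloor,\qquad b=c_2\delta^{2/p}K^2,\qquad s=\lceil4nb^{-\beta}\rceil,\qquad t_*=2^{K/p}.
$$
Here $c_1$ is small enough that $(2C_1)^K\le\sqrt n$, and $c_2$ is a small constant chosen below. Then $n/\log^2n\le s\le n$.

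Since $S\le n$, Jensen's inequality gives $\sum_i\lambda_i^\beta\le n$. Therefore
$$d_A(t)\le\sum_i\min(1,\lambda_i/t)\le nt^{-\beta}.\tag{1}$$
In particular, Lemma 3 applies to every $w\le1/b$.

Since $0<\alpha<m$, there is $c_*>0$ with
$$\lambda^\alpha=c_*\int_0^\infty\Big(\frac\lambda{\lambda+t}\Big)^mt^{\alpha-1}\,dt .$$
Let $f(\lambda)$ be the contribution of $t>t_*$ to the right side. The estimator is
$$
\widehat S=c_*\int_0^{t_*}t^{\alpha-1}\int\log\widehat F(w)\,d\mu_t(w)\,dt+\sum_if\big(\sigma_i(Y/s)^2\big).
$$

*The first term.* Replacing $\widehat F$ by $F$ changes this term by at most $Ct_*^\alpha C_1^K\le C\sqrt n$ in $L^1$. So the change is at most $n^{3/4}$ with probability $1-O(n^{-1/4})$. After the replacement, Lemma 5 shows that the term differs from $\sum_i(\lambda_i^\alpha-f(\lambda_i))$ by at most
$$
Cn\Big(2^{-K}t_*^\alpha+\int_0^\infty e^{-2K\sqrt{t/b}}\,t^{\alpha-1}dt\Big)\le Cn\big(2^{-K/2}+(b/K^2)^\alpha\big).
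$$
This is at most $\delta n/2$ if $c_2$ is small and $n$ is large.

*The second term.* Put $v=t_*^{(m-\alpha)/(2m)}=n^{\Omega(1)}$. Let $A'=GA/\sqrt s$. Let $\lambda_i'$ and $\lambda_i''$ be the squared singular values of $A'$ and $Y/s$, padded with zeros to length $n$.

Apply (T4) with $u=\log n$ to $X=A(A^TA+vI)^{-1/2}$. By (1), $\|X\|_F^2=d_A(v)\le n^{1-\Omega(1)}$. With probability at least $1-1/n$,
$$(1-\xi)(A^TA+vI)\preceq A'^TA'+vI\preceq(1+\xi)(A^TA+vI),\qquad \xi=n^{-\Omega(1)}.$$
On this event $\lambda_i'+v\in(1\pm\xi)(\lambda_i+v)$, and so
$$d_{A'}(v)=\sum_{i\le n}\Big(1-\frac v{\lambda_i'+v}\Big)\le d_A(v)+\xi n\le n^{1-\Omega(1)}.$$
We can therefore repeat the argument with $A'^T$ and $H$. With probability at least $1-2/n$,
$$|\lambda_i''-\lambda_i|\le n^{-\Omega(1)}(\lambda_i+v)\quad\text{for all }i.$$

The function $f$ is increasing, satisfies $f(a\lambda)\le a^mf(\lambda)$ for $a\ge1$, and obeys
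$$f(\lambda)\le\min\{\lambda^\alpha,\ C\lambda^mt_*^{\alpha-m}\}.$$
If $\lambda_i\ge v$, these facts give $|f(\lambda_i'')-f(\lambda_i)|\le n^{-\Omega(1)}\lambda_i^\alpha$. If $\lambda_i<v$, both values are at most $Cv^mt_*^{\alpha-m}=n^{-\Omega(1)}$. So the second term is within $n^{1-\Omega(1)}$ of $\sum_if(\lambda_i)$.

Since $\delta\ge(\log n)^{-p}$, the total error is at most $\delta n$. ∎

**Proof of the upper bound in Theorem 1.** Take $\delta=c\varepsilon\le1/8$, with $c$ small enough that relative error $8\delta$ in $S$ gives relative error $\varepsilon$ in $S^{1/p}$. If $\delta^{1/p}\log n$ is below a large constant, store all of $A$. Otherwise use the sketch of Proposition 6. It remains to remove the assumption $S\le n$.

If $Y=0$, output $0$; for $A\ne0$ this has probability zero. For $U>0$, define
$$\widehat S_U=\frac Un\,\widehat S\big((n/U)^{1/p}Y\big).$$
If $U\ge S$, then $|\widehat S_U-S|\le\delta U$ with probability at least $1-n^{-c}$.

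By Lemma 3 with $j=1$, $\|Y/s\|_F^2$ is within a factor $n$ of $\|A\|_F^2$ with probability at least $1-37/n$. Also $\|A\|_F$ and $\|A\|_p$ differ by at most a factor $n^{|1/p-1/2|}$. So the decoder can compute a power of two $U_0$ that, on this event, lies in $[S,n^CS]$. By a union bound, with probability $1-o(1)$ the inequality $|\widehat S_U-S|\le\delta U$ holds for all $O(\log n)$ powers of two in that interval.

Try $U=U_0,U_0/2,\dots$, and stop at the first $U$ with $\widehat S_U\ge U/4$. If we do not stop at $U$, then $S<3U/8$, so the next value is still at least $S$. We stop at the latest when $U<2S$. At the stopping value $S\ge U/8$, so $|\widehat S_U-S|\le8\delta S$. Output $\widehat S_U^{1/p}$, or $0$ if the search never stops. The sketch dimension is
$$s^2\le\frac{Cn^2}{(\varepsilon^{1/p}\log n)^{2\min(p,2)}}.\qquad∎$$

## 3. Tools for the lower bound

From now on $p$ is not even, so $m-1<\alpha<m$. Matrix spaces carry the Frobenius inner product, and $P_E$ is the orthogonal projection onto a subspace $E$. For an operator on such a space, $\|\cdot\|_F$ is the Hilbert–Schmidt norm.

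### 3.1 Moment-matched amplitudes

**Lemma 7.** Let $R\ge2m$ and let $K\ge2$ be an integer. There are symmetric, finitely supported probability measures $\nu_0,\nu_1$ on $[-\sqrt RK,\sqrt RK]$ with equal moments through degree $2K$, such that
$$
\gamma:=\nu_1(\{\pm1\})\ge cR^{1-m},\qquad \int|x|^p\,d\nu_0\le\eta\gamma,\qquad \eta:=C\big(R^{\alpha-m}+R^{m-1-\alpha}\big).
$$
The constants $c,C$ depend only on $p$. In particular, $\eta\to0$ as $R\to\infty$, uniformly in $K$.

*Proof.* Consider the polynomial
$$
\omega(x)=(x-1)\Big(1-\frac x{2R}\Big)\prod_{l=0}^{m-1}\Big(x-\frac lR\Big)\prod_{j=1}^K\Big(1-\frac x{Rj^2}\Big).
$$
Its roots are simple and nonnegative. Give the root $x$ the weight $w_x=1/\omega'(x)$. By Lagrange interpolation, $\sum_xw_xx^i=0$ for $0\le i\le K$.

Directly from the product,
$$1\le w_1\le C,\qquad |w_{l/R}|\le CR^{m-1},\qquad |w_{2R}|\le CR^{-m}.$$
For $x=Rj^2$, use $|1-j^2/2|\ge j^2/4$ and
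$$\prod_{1\le l\le K,\ l\ne j}\Big|1-\frac{j^2}{l^2}\Big|=\frac{(K-j)!\,(K+j)!}{2\,(K!)^2}\ge\frac12 .$$
These give $|w_x|\le Cx^{-m}j^{-2}$. Hence $\sum_x|w_x|\le CR^{m-1}$ and $\sum_{x\ne1}|w_x|x^\alpha\le\eta$.

The positive and negative parts of $\sum_xw_x\delta_x$ have the same mass. Normalize them, and split each atom $x$ equally between $\pm\sqrt x$. The positive part gives $\nu_1$ and the negative part gives $\nu_0$. ∎

### 3.2 Changing one amplitude at a time

Let $x,y\in\mathbb R^n$ be independent Gaussian vectors. For every matrix $M$ and even $j\ge2$,
$$
\mathbb E(x^TMy)^j=(j-1)!!\;\mathbb E\|My\|^j\le((j-1)!!)^2\|M\|_F^j\le j!\,\|M\|_F^j.\tag{2}
$$
The middle step is Jensen's inequality in a singular basis of $M$.

**Lemma 8.** Let $\Gamma$ be a centered Gaussian vector in a subspace $E\subseteq\mathbb R^{n\times n}$, with invertible covariance $\Sigma$, and put $Q=\Sigma^{-1}P_E$. Let $\nu_0,\nu_1$ be symmetric laws on $[-B,B]$ with equal moments through degree $2K$. Put
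$$\delta=\mathbb P\big(\|Q(xy^T)\|_F>1/(2B^2)\big).$$
For $a\in\{0,1\}$, let $\mathcal L_a$ be the law of $\Gamma+P_E\sum_{i=1}^Nd_ix_iy_i^T$. Here $d_i\sim\nu_a$, the vectors $x_i,y_i$ are Gaussian, and all variables are independent. Then
$$d_{\rm TV}(\mathcal L_0,\mathcal L_1)\le N(\delta+2^{-K}).$$

*Proof.* Change the law of one $d_i$ at a time. Adding the other, independent, summands cannot increase total variation. So it suffices to treat $N=1$.

Write $X=xy^T$, and call $X$ *good* if $\|QX\|_F\le1/(2B^2)$. Given $d$ and $X$, the density of $\Gamma+dP_EX$ relative to the law of $\Gamma$ is
$$L_{d,X}(z)=\exp\big(d\langle QX,z\rangle-d^2\langle QX,X\rangle/2\big).$$
These densities satisfy $\mathbb E\,L_{d,X}(\Gamma)L_{d',X'}(\Gamma)=\exp(dd'\langle QX,X'\rangle)$. Put
$$h(z)=\mathbb E_X\Big[\mathbf 1_{X\text{ good}}\int L_{t,X}(z)\,d(\nu_1-\nu_0)(t)\Big].$$
The total variation is at most $\delta+\frac12(\mathbb Eh(\Gamma)^2)^{1/2}$.

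Let $\Delta_j$ be the difference of the $j$th moments of $\nu_1$ and $\nu_0$. It vanishes unless $j$ is even and $j>2K$, and $|\Delta_j|\le2B^j$. With $X'$ an independent copy of $X$,
$$
\mathbb Eh(\Gamma)^2=\sum_{j>2K,\ j\text{ even}}\frac{\Delta_j^2}{j!}\,\mathbb E\big[\mathbf 1_{X,X'\text{ good}}\langle QX,X'\rangle^j\big].
$$
Every integrand is nonnegative, so we may drop the condition on $X'$ and apply (2) with $M=QX$. The sum is then at most $4\sum_{j>2K,\ j\text{ even}}2^{-j}=\frac43\,4^{-K}$. ∎

### 3.3 Low-rank noise masks every small subspace

Let $E$ be a $k$-dimensional space of *symmetric* $2n\times2n$ matrices. For a Gaussian $z\in\mathbb R^{2n}$, let $T:E\to\mathbb R^{2n}$ be the map $TM=Mz$.

Let $Q$ be a fixed positive definite operator on $E$, with eigenvalues $q_l$ and orthonormal eigenvectors $M_l$. Put
$$
\tau=\operatorname{tr}Q,\qquad\phi=\operatorname{tr}Q^2,\qquad W=\mathbb E\,TQT^*=\sum_lq_lM_l^2,\qquad Q_+=(Q^{-1}+T^*T)^{-1}.
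$$

**Lemma 9.**

(a) $\displaystyle \mathbb E\|(I+W)^{-1}TQ\|_F^2\ge\frac12\Big(\frac{\tau}{\sqrt k+\tau}\Big)^2$.

(b) If $Q\preceq I$, then $\displaystyle \mathbb E\operatorname{tr}Q_+^2\le\phi-\frac{\phi^{3/2}}{16(\sqrt k+\tau)}$.

*Proof.* Work in an eigenbasis of $W$. Its eigenvalues $w_i\ge0$ sum to $\tau$. Define
$$u_l=\sum_{i,j}M_l(i,j)^2\min(w_i,w_j).$$
For $\ell\in\{1,2\}$, symmetry of $M_l$ and Jensen's inequality give
$$
\operatorname{tr}M_l(I+W)^{-\ell}M_l=\sum_{i,j}M_l(i,j)^2\,\frac{(1+w_i)^{-\ell}+(1+w_j)^{-\ell}}2\ge\frac1{2(1+u_l)^\ell}.\tag{3}
$$
Bessel's inequality gives $\sum_lM_l(i,j)^2\le1$. By Jensen's inequality again,
$$\sum_lu_l^2\le\sum_{l,i,j}M_l(i,j)^2\,w_iw_j\le\tau^2.$$
Therefore
$$\Big(\sum_l(1+u_l)^2\Big)^{1/2}\le\sqrt k+\tau.\tag{4}$$

(a) The left side equals $\sum_lq_l^2\operatorname{tr}M_l(I+W)^{-2}M_l$. By (3), this is at least $\frac12\sum_lq_l^2/(1+u_l)^2$. Now apply Cauchy–Schwarz and (4).

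(b) Put $\Pi=\frac14(I+W)^{-1}$ and $J=T^*\Pi T\preceq T^*T$. Since $(1+x)^{-1}\le1-x+x^2$ for $x\ge0$,
$$Q_+\preceq(Q^{-1}+J)^{-1}\preceq Q-QJQ+QJQJQ .$$
Also $Q_+\preceq Q$, so
$$\operatorname{tr}Q_+^2\le\operatorname{tr}QQ_+\le\phi-\operatorname{tr}Q^3(J-JQJ).$$

For $M\in E$ we have $\mathbb E\langle M,JM\rangle=\operatorname{tr}M\Pi M$. By (T2), Bessel's inequality and $q_l\le1$,
$$
\begin{aligned}
\mathbb E\langle M,JQJM\rangle&=\sum_lq_l\,\mathbb E(z^TM_l\Pi Mz)^2\\
&\le\sum_lq_l\big(\langle M_l,\Pi M\rangle^2+2\|M_l\Pi M\|_F^2\big)\\
&\le\operatorname{tr}M\Pi(I+2W)\Pi M\ \le\ \tfrac12\operatorname{tr}M\Pi M .
\end{aligned}
$$
Taking $M=M_l$ and using (3),
$$\phi-\mathbb E\operatorname{tr}Q_+^2\ge\frac1{16}\sum_l\frac{q_l^3}{1+u_l}.$$
Hölder's inequality gives
$$\phi^{3/2}\le\Big(\sum_l\frac{q_l^3}{1+u_l}\Big)\Big(\sum_l(1+u_l)^2\Big)^{1/2},$$
and (4) finishes the proof. ∎

Now let $E$ be any $k$-dimensional subspace of $\mathbb R^{n\times n}$. Given $\kappa>0$ and independent Gaussian vectors $g_t,h_t\in\mathbb R^n$, let $\Sigma_r$ be the self-adjoint operator on $E$ with
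$$
\langle M,\Sigma_rM\rangle=\kappa\|M\|_F^2+\frac12\sum_{t=1}^r\big(\|M^Tg_t\|^2+\|Mh_t\|^2\big).\tag{5}
$$
Identify $M$ isometrically with the symmetric matrix $2^{-1/2}\begin{pmatrix}0&M\\M^T&0\end{pmatrix}$, and put $z_t=(g_t,h_t)$. Then $\Sigma_r=\kappa I+\sum_{t\le r}T_t^*T_t$, where the $T_t$ are independent copies of $T$.

**Proposition 10.** Let $n$ be sufficiently large, $\kappa=n^{9/10}$, $k\ge n$, and $r\ge34\sqrt k$. With probability at least $0.95$,
$$\|\Sigma_r^{-1}\|_F\le1000\sqrt k/r .$$

*Proof.* Put $r_0=\lceil16\sqrt k\rceil$.

*Step 1: $\operatorname{tr}\Sigma_{r_0}^{-1}\le2\sqrt k$ with probability $1-o(1)$.*

In this step we allow any $\kappa\ge n^{9/10}$. Deleting one term $T_t^*T_t$ changes $\Sigma_{r_0}^{-1}$ by a positive semidefinite operator of rank at most $2n$ and norm at most $1/\kappa$. By (T3),
$$\operatorname{Var}\operatorname{tr}\Sigma_{r_0}^{-1}\le r_0(2n/\kappa)^2=O(\sqrt k\,n^{1/5})=o(k).\tag{6}$$
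So it suffices to show that $\mathbb E\operatorname{tr}\Sigma_{r_0}^{-1}<\sqrt k$. This expectation is continuous in $\kappa$ and tends to $0$ as $\kappa\to\infty$. If the claim fails, we can therefore fix $\kappa\ge n^{9/10}$ at which it *equals* $\sqrt k$. We derive a contradiction.

Write $Q=\Sigma_{r_0-1}^{-1}$, $T=T_{r_0}$ and $Q_+=\Sigma_{r_0}^{-1}$, and use the notation of Lemma 9 conditionally on $Q$. We have
$$\operatorname{tr}Q_+=\operatorname{tr}Q_+\Sigma_{r_0}Q_+\ge\sum_{t\le r_0}\|T_tQ_+\|_F^2.$$
By exchangeability,
$$\mathbb E\|TQ_+\|_F^2\le\sqrt k/r_0\le1/16 .\tag{7}$$

Let $V=TQT^*$. The resolvent identity gives $TQ=(I+V)TQ_+$, so
$$(I+W)^{-1}TQ=TQ_++(I+W)^{-1}(V-W)TQ_+.\tag{8}$$
The last term has Frobenius norm at most $\|V-W\|_F\|z\|/\kappa$.

Entry $(i,j)$ of $V$ is the quadratic form in $z$ with coefficients $\sum_lq_lM_l(i,i')M_l(j,j')$. By orthonormality, the squares of these coefficients, summed over $i,i',j,j'$, total $\phi$. Hence (T2) gives $\mathbb E_z\|V-W\|_F^2\le2\phi\le2k/\kappa^2$. Applying Cauchy–Schwarz and the $L^4$ bound of (T2) to each entry gives
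$$\mathbb E\big[\|V-W\|_F^2\|z\|^2\big]/\kappa^2\le Cnk/\kappa^4=O(n^{-3/5}).$$
With (7), the right side of (8) has $L^2$ norm at most $1/4+o(1)$.

On the other hand, (6) shows that $\tau\ge\operatorname{tr}Q_+\ge(1-o(1))\sqrt k$ with probability $1-o(1)$. By Lemma 9(a), the left side of (8) has $L^2$ norm at least $1/\sqrt8-o(1)$. This is a contradiction.

*Step 2: from the trace to the Frobenius norm.*

Return to $\kappa=n^{9/10}$. Condition on the first $r_0$ terms, with $\operatorname{tr}\Sigma_{r_0}^{-1}\le2\sqrt k$. All later inverses have trace at most $2\sqrt k$ and are $\preceq I$. Let $y_t=\mathbb E\operatorname{tr}\Sigma_{r_0+t}^{-2}$ under this conditioning. Lemma 9(b) and Jensen's inequality give
$$y_{t+1}\le y_t-\frac{y_t^{3/2}}{48\sqrt k}.$$
By convexity of $y^{-1/2}$, it follows that $y_{t+1}^{-1/2}\ge y_t^{-1/2}+1/(96\sqrt k)$. Since $r-r_0\ge r/2$, we get $y_{r-r_0}\le(192\sqrt k/r)^2$. By Markov's inequality, the conditional failure probability is at most $0.192^2<0.04$. ∎

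## 4. The lower bound in Theorem 1

### 4.1 Reduction to testing

Suppose random matrices $A_0,A_1$ have the following two properties.

1. $d_{\rm TV}(P_EA_0,P_EA_1)\le0.1$ for every $k$-dimensional subspace $E$.
2. There is a fixed threshold such that, with probability at least $0.95$ in each case, all valid estimates for $A_0$ lie below it and all valid estimates for $A_1$ lie above it.

Then no valid sketch has dimension at most $k$. Indeed, such a sketch would identify a uniformly random label $a\in\{0,1\}$ from $A_a$ with probability at least $2/3-0.05$. The same would hold for some fixed value of its randomness. That fixed sketch is a function of $P_EA_a$ for some $k$-dimensional $E$, so by property 1 it succeeds with probability at most $0.55$.

### 4.2 The hard pair

Put $K=\lceil2\log_2n\rceil$, $B=\sqrt RK$ and $N=\lfloor n/32\rfloor$, and take $\nu_0,\nu_1$ from Lemma 7. For parameters $\theta,\kappa>0$ and $r\le n/64$, define
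$$
A_a^\circ=\frac1n\sum_{i=1}^Nd_ix_iy_i^T+\frac\theta n\sum_{t=1}^r\big(g_t\xi_t^T+\zeta_th_t^T\big),\qquad
A_a=A_a^\circ+\frac{\theta\sqrt{2\kappa}}n\,Z .\tag{9}
$$
Here $d_i\sim\nu_a$, all the vectors and the $n\times n$ matrix $Z$ are Gaussian, and everything is independent. We record two facts.

**(F1)** Conditionally on the $g_t,h_t$, the observation $nP_EA_a$ has the form in Lemma 8. The noise covariance is $2\theta^2\Sigma_r$, with $\Sigma_r$ as in (5).

**(F2)** We can write $A_a^\circ=U\Delta V^T$ with $\Delta=\operatorname{diag}(d_1,\dots,d_N,\theta,\dots,\theta)$. Here $\sqrt n\,U$ and $\sqrt n\,V$ are Gaussian matrices with $N+2r\le n/16$ columns. Let $\mathcal G$ be the event that all singular values of $U$ and $V$ lie in $[1/2,2]$. It is independent of the $d_i$, and $\mathbb P(\mathcal G)\ge1-4e^{-n/32}$ by (T1). On $\mathcal G$,
$$\tfrac14\sigma_i(\Delta)\le\sigma_i(A_a^\circ)\le4\sigma_i(\Delta)\quad\text{for all }i,$$
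where the singular values of $\Delta$ are padded with zeros.

For the rest of this section, $\kappa=n^{9/10}$. Let $R$ and $\Lambda_0>0$ be constants, to be chosen in terms of $p$ and $\varepsilon_0$. For $\Lambda_0\le\Lambda\le K^p/64$, set
$$
(\theta,r)=\begin{cases}\big(K,\ \lfloor\Lambda n/K^p\rfloor\big),&p<2,\\[2pt] \big(\Lambda^{1/p},\ \lfloor n/64\rfloor\big),&p>2.\end{cases}
$$
In both cases $c\le\theta\le K$, $r\le n/64$ and $r\theta^p\le\Lambda n$. For large $n$,
$$
k_\Lambda:=\Big\lfloor\Big(\frac{r\theta^2}{3000B^2}\Big)^2\Big\rfloor\ \ge\ c\,n^2\Big(\frac{\Lambda^{1/p}}K\Big)^{2\min(p,2)}.\tag{10}
$$
All asymptotic statements below are uniform in $\Lambda$ and $E$.

### 4.3 The observations are close

**Proposition 11.** For large $n$, property 1 holds with $k=k_\Lambda$.

*Proof.* We have $k\ge n$, and $r\ge3000\sqrt k$ because $\theta\le B$. Condition on vectors $g_t,h_t$ for which the conclusion of Proposition 10 holds. Then $Q=(2\theta^2\Sigma_r)^{-1}P_E$ satisfies
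$$\|Q\|_F\le\frac{500\sqrt k}{r\theta^2}\le\rho:=\frac1{6B^2},\qquad\|Q\|\le Cn^{-9/10}.$$

We bound the quantity $\delta=\mathbb P(\|Q(xy^T)\|_F>3\rho)$ of Lemma 8. The seminorm $v(y)=(\mathbb E_x\|Q(xy^T)\|_F^2)^{1/2}$ is $\sqrt n\|Q\|$-Lipschitz, and $\mathbb Ev(y)^2=\|Q\|_F^2\le\rho^2$. For $\|y\|\le2\sqrt n$, the function $x\mapsto\|Q(xy^T)\|_F$ is $2\sqrt n\|Q\|$-Lipschitz and has mean at most $v(y)$. By (T1),
$$\delta\le e^{-n/2}+2\exp\Big(-\frac{\rho^2}{8n\|Q\|^2}\Big)\le n^{-2}.$$

Lemma 8 bounds the conditional total variation by $2/n$. The $g_t,h_t$ have the same law under both labels, so the unconditional total variation is at most $0.05+2/n$. ∎

### 4.4 The norms are separated

**Proposition 12.** Let $\psi_a=\mathbb E[\|A_a^\circ\|_p^p\mid\mathcal G]$, and let $\gamma,\eta$ be as in Lemma 7.

(a) With probability $1-o(1)$, $\|A_a\|_p^p=\psi_a+o(n)$.

(b) $\psi_0\le4^p(\eta\gamma N+2\Lambda n)$ and $\psi_1\ge4^{-p}\gamma N$.

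(c) If $\eta\le16^{-p}/4$ and $\theta\ge\theta_0$, for a constant $\theta_0=\theta_0(p,R)\ge32$, then $\psi_1-\psi_0\ge4^{-p}\gamma N/2$.

*Proof.* (a) Let $\Psi(X)=\sum_i\min(\sigma_i(X),4B)^p$. On $\mathcal G$ we have $\Psi(A_a^\circ)=\|A_a^\circ\|_p^p$. Since $0\le\Psi\le n(4B)^p$ and $\mathcal G$ fails with exponentially small probability, $\mathbb E\Psi(A_a^\circ)=\psi_a+o(1)$.

The matrix $A_a^\circ$ is a sum of at most $n$ independent matrices of rank at most one. By interlacing, replacing one of them changes $\#\{i:\sigma_i>t\}$ by at most $2$ for each $t$. It therefore changes $\Psi$ by at most $2(4B)^p$. By (T3), $\operatorname{Var}\Psi(A_a^\circ)=O(n\log^{2p}n)$.

Finally, $\|A_a-A_a^\circ\|=O(n^{-1/20}\log n)$ with probability $1-o(1)$. On $\mathcal G$ the singular values of $A_a^\circ$ are $O(\log n)$, so this perturbation changes each $p$th power by $o(1)$.

(b) This is immediate from (F2) and Lemma 7.

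(c) Fix a smooth even function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-1/8,1/8]$ and $0$ outside $(-1/4,1/4)$. Write $|x|^p=f_1(x)+f_2(x)$, where $f_1(x)=|x|^p\chi(x/\theta)$. Condition on $U,V$ satisfying $\mathcal G$, so that only the $d_i$ are random.

By (F2), the singular values corresponding to the entries $\theta$ of $\Delta$ are at least $\theta/4$, where $f_1$ vanishes. Those corresponding to entries $\pm1$ lie in $[1/4,4]$, where $f_1(x)=x^p$. Hence
$$
\mathbb E\sum_if_1(\sigma_i(A_1^\circ))-\mathbb E\sum_if_1(\sigma_i(A_0^\circ))\ge(4^{-p}-4^p\eta)\gamma N\ge\tfrac34\,4^{-p}\gamma N.
$$

Since $2m>p$, scaling gives $\|f_2^{(2m)}\|_\infty\le C\theta^{p-2m}$. By (T5) and symmetrization, some even polynomial $P$ of degree at most $2K$ approximates $f_2$ on $[-4B,4B]$ within $CR^m\theta^{p-2m}$.

The sum $\sum_{i\le n}P(\sigma_i(A_a^\circ))$ is a polynomial of degree at most $2K$ in the independent variables $d_i$. Its expectation is therefore the same for $a=0$ and $a=1$. So the two expectations of $\sum_if_2(\sigma_i(A_a^\circ))$ differ by at most $CnR^m\theta^{p-2m}$. This is at most $\frac14\,4^{-p}\gamma N$ when $\theta_0$ is large. Averaging over $U,V$ proves (c). ∎

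### 4.5 Choice of parameters

We may assume that $n$ is large, because $k_{p,\varepsilon}(n)\ge1$ always.

*Small $\varepsilon$.* Fix $R$ with $\eta\le16^{-p}/4$, and put $\Lambda_0=\theta_0^p$. Then $\theta\ge\theta_0$, and Proposition 12 gives
$$\psi_1-\psi_0\ge cn,\qquad\psi_0\le C\Lambda n.$$
By Proposition 12(a), property 2 holds whenever $\varepsilon\le c_3/\Lambda$, for a small constant $c_3$. For $\varepsilon\le\varepsilon_1:=c_3/\Lambda_0$, take
$$\Lambda=\min\{c_3/\varepsilon,\ K^p/64\}.$$
Proposition 11 and (10) give
$$k_{p,\varepsilon}(n)>k_\Lambda\ge\frac{c\,n^2}{\max\{1,\varepsilon^{1/p}\log n\}^{2\min(p,2)}}.$$

*The range $\varepsilon_1<\varepsilon\le\varepsilon_0$.* By Proposition 12(b),
$$\frac{\psi_0}{\psi_1}\le16^p\Big(\eta+\frac{2\Lambda n}{\gamma N}\Big).$$
Choose $R$ to be a large constant, and then $\Lambda=\Lambda_0$ to be a small constant, so that this ratio is at most $\frac12\big(\frac{1-\varepsilon_0}{1+\varepsilon_0}\big)^p$. Since $\psi_1\ge cn$, property 2 holds. Hence $k_{p,\varepsilon}(n)\ge cn^2/(\log n)^{2\min(p,2)}$, which is the claimed bound in this range.

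This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Take $p=1$. Lemma 7 then gives $\gamma\ge c$ and $\eta\le C/\sqrt R$, with absolute constants. Let $R=C_2D^2$ for a large constant $C_2$, and suppose
$$1\le k\le\frac{c_4n^2}{D^4\log^5n}$$
for a small constant $c_4$. If no such $k$ exists, the theorem is trivial. Otherwise $n$ is large.

Use the pair (9) with
$$
j=2\lceil\log n\rceil,\qquad\theta=B\sqrt{ej},\qquad\kappa=1/n,\qquad r=\lceil160\sqrt k\log n\rceil .
$$
For small $c_4$ we have $r\theta\le n/\sqrt R$, and in particular $r\le n/64$.

*Property 1.* Put $\phi_t=\operatorname{tr}\Sigma_t^{-2}$. This sequence is nonincreasing, and $\phi_0\le n^4$. If $\phi_t>1$, the operator $Q'=\Sigma_t^{-1}/\sqrt{\phi_t}$ has Frobenius norm $1$ and trace at most $\sqrt k$. Moreover,
$$\Sigma_{t+1}^{-1}\preceq\sqrt{\phi_t}\,\big(Q'^{-1}+T_{t+1}^*T_{t+1}\big)^{-1}.$$
Applying Lemma 9(b) to $Q'$ gives
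$$\mathbb E[\phi_{t+1}\mathbf 1_{\phi_{t+1}>1}]\le\Big(1-\frac1{32\sqrt k}\Big)\mathbb E[\phi_t\mathbf 1_{\phi_t>1}].$$
Hence $\phi_r\le1$ with probability at least $1-1/n$.

On this event, $Q=(2\theta^2\Sigma_r)^{-1}P_E$ has $\|Q\|_F\le1/(2\theta^2)$. Expand $\|Q(xy^T)\|_F^2$ in an eigenbasis of $Q$. Minkowski's inequality and (2) show that $\|Q(xy^T)\|_F$ has $L^j$ norm at most $j\|Q\|_F\le1/(2eB^2)$. By Markov's inequality, Lemma 8 applies with $\delta\le e^{-j}\le n^{-2}$. The total variation is therefore at most $3/n$.

*Property 2.* With probability $1-o(1)$ we have $\|Z\|\le3\sqrt n$, and then $\|A_a-A_a^\circ\|_1\le5\theta$. Combine this with (F2), Markov's inequality for $a=0$, and Chebyshev's inequality for $a=1$. For large $C_2$, each of the following holds with probability at least $0.95$:
$$
\|A_0\|_1\le4\sum_i|d_i|+8r\theta+5\theta\le\frac{Cn}{\sqrt R},\qquad
\|A_1\|_1\ge\tfrac14\#\{i:|d_i|=1\}-5\theta\ge cn .
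$$
The constants $c,C$ here do not depend on $C_2$. The ratio of the two bounds is $(c/C)\sqrt{C_2}\,D$, which exceeds $D$ when $C_2$ is large. The reduction in Section 4.1 now rules out every sketch of dimension at most $k$. ∎
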